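# Slice knots detect exotic closed four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A knot *detects exotica* if it is smoothly slice in one closed 4-manifold but not in a homeomorphic one. We prove that the Conway knot detects exotica. So does every knot outside the intersection of the bipolar filtration, or outside the intersection of the solvable filtration. We construct arbitrarily large finite families of smooth structures that are pairwise distinguished by slice knots. We also give an exotic pair with $\pi_1=\mathbb Z/2$ and $b_2=1$ that is distinguished by an explicit knot.

## 1. Introduction

Manifolds are smooth and oriented. Homeomorphisms and codimension-zero embeddings preserve orientation. A bar denotes reversed orientation or mirror image.

A knot $K\subset S^3$ is *slice in* a closed connected 4-manifold $X$ if it bounds a smooth disk in $X\setminus\operatorname{int}B^4$. It is *H-slice in* $X$ if the disk can be chosen null-homologous.

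**Definition.** $K$ *detects exotica* if there are homeomorphic closed 4-manifolds $X,X'$ such that $K$ is slice in $X$ but not in $X'$.

A knot that is slice in $B^4$ is slice in every $X$, so it does not detect exotica. Reversing orientations shows that $K$ detects exotica if and only if $\overline K$ does.

### Previous work

Piccirillo [P] proved that the Conway knot is not slice by treating sliceness as an embedding problem for the knot trace. A main motivation for such methods is a strategy going back to Casson: distinguish smooth structures on a closed 4-manifold by their slice knots [FGMW, MP]. The best results on this problem that I have been able to consult are these.

- Manolescu, Marengon and Piccirillo [MMP] distinguished $K3\#\overline{\mathbb{CP}}^2$ from $3\mathbb{CP}^2\#20\overline{\mathbb{CP}}^2$ by *H-sliceness*. Their knot, the trefoil, is slice in both.
- Lidman and Piccirillo [LP] distinguished two closed 4-manifolds with *the same cohomology ring* by sliceness of the figure-eight knot. They noted in 2025 that the strategy had never been run successfully for a homeomorphic pair.

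The Conway knot is now known to have infinite concordance order [DKLT, GP]. It follows from [GP] that it is not slice in any homotopy 4-sphere.

Torres [T] cites a 2026 OpenAI preprint, *Exotic four-spheres detected by Khovanov homology*, of which I have seen only the title. If its argument uses slice knots, it has priority for the bare existence of a knot that detects exotica. Our theorems concern prescribed knots, including the Conway knot, torus knots and the figure-eight knot. These are slice in no homotopy sphere, so they cannot arise that way. Nothing below depends on that preprint.

### Results

**Theorem A.** *Suppose that $K$ does not detect exotica. Then:*

1. *$K$ is H-slice in $\#^m\mathbb{CP}^2$ and in $\#^m\overline{\mathbb{CP}}^2$ for some $m$;*
2. *$K$ is $n$-bipolar [CHH] and $(n)$-solvable [COT] for every $n$.*

Thus $K$ detects exotica if it is not algebraically slice, or if Casson–Gordon invariants obstruct its sliceness [COT]. It also does so if $\tau(K)\ne0$ [OS] or $s(K)\neq0$ [MMSW]. To my knowledge, no non-slice knot is known to be $n$-bipolar for all $n$ (compare [Cha]). If there is none, the knots that detect exotica are exactly the non-slice knots.

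**Theorem B.** *Let $K$ have unknotting number $k$, and suppose that $K$ is not H-slice in any $\#^m\mathbb{CP}^2$. Then there are a closed aspherical 4-manifold $Z$ and a manifold $X'$ homeomorphic to $X=Z\#k\mathbb{CP}^2$ such that $K$ is slice in $X$ but not in $X'$.*

*This applies, with $k=1$, to one of the two mirror images of the Conway knot. In particular, the Conway knot detects exotica.*

**Theorem C.** *Let $\Pi$ be a finite set of odd primes. There are pairwise homeomorphic closed 4-manifolds $X_I$, indexed by the subsets $I\subset\Pi$, with the following property. For $q\in I$, the torus knot $\overline{T_{2,q}}$ is slice in $X_I$. For $q\in\Pi\setminus I$, neither $T_{2,q}$ nor its mirror is slice in $X_I$.*

Let $Z_1$ be the quotient of $S^2\times S^2$ by the product of the antipodal maps.

**Theorem D.** *There is an explicit knot that is slice in $Z_1\#\overline{\mathbb{CP}}^2$ but not in any of the exotic copies of this manifold constructed by Stipsicz and Szabó [SS]. These manifolds have $\pi_1=\mathbb Z/2$ and $b_2=1$.*

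None of our examples is simply connected, and we do not prove unconditionally that every non-slice knot detects exotica.

The difficulty in each theorem is to exclude disks in *every* homology class. For Theorems A–C we hide a knot trace by cork twists, and then close up with Davis's reflection trick. The closed manifold has a great deal of homology. However, a trace is simply connected, so it lifts to the universal cover, where we control all classes. Theorem D has an independent proof.

## 2. Preliminaries

**Traces.** Let $X_n(J)$ be $B^4$ with an $n$-framed 2-handle attached along $J$. We use the trace embedding lemma throughout:

> $K$ bounds a disk of class $\xi$ in $X\setminus\operatorname{int}B^4$ if and only if $X_n(\overline K)$, with $n=\xi^2$, embeds in $X$ with a generator of $H_2$ mapping to $\xi$.

The trace is the union of the removed ball and a tubular neighborhood of the disk.

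**Boundary sums.** All summands in our boundary sums have connected boundary. If each $V_i$ embeds in $V_i'$, then $\natural V_i$ embeds in the interior of $\natural V_i'$, inducing the direct sum of the maps on $H_2$. To see this, push the $V_i$ into the interior and join them by 1-handles in their connected complement.

**Lemma 2.1.** *Let $B=\natural S_j$, where each $S_j$ is a Stein domain with $H_2(S_j)=\mathbb Ze_j$ and $e_j^2\ge0$. Let $J$ have Seifert genus $g\geq1$. Suppose that $X_n(J)$ embeds in $B$ with generator $\xi=\sum d_je_j$. Then $d_j=0$ whenever $|c_1(S_j)(e_j)|\ge2g$.*

*Proof.* Assume $\xi\neq0$. Conjugating a Stein structure preserves the orientation and negates $c_1$. So we may arrange that $d_j\,c_1(S_j)(e_j)\ge0$ for all $j$. The boundary sum is Stein, and a capped Seifert surface represents $\xi$. The adjunction inequality for Stein domains ([LM], [GS, Theorem 11.4.7]) gives
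$$2g-2\ \ge\ \xi^2+|c_1(B)(\xi)|\ \ge\ \sum_j|d_j|\,|c_1(S_j)(e_j)|.\qquad\square$$

**Signature defects.** Let $\sigma_K(\omega)$ denote the Levine–Tristram signature. Let $E$ be a compact 4-manifold and $\chi$ a finite-order character of $H_1(E)$. The difference $\operatorname{sign}_\chi E-\operatorname{sign}E$ of twisted and ordinary signatures is the sum of the Casson–Gordon invariants $\sigma(M,\chi)$ of the components $M$ of $\partial E$. This invariant vanishes for the trivial character.

Suppose that a prime $p$ divides $n\ge0$, and that $\chi$ sends the meridian of $K$ to $\omega=e^{2\pi ir/p}$ with $0<r<p$. With suitable sign conventions,
$$\sigma(S^3_n(K),\chi)=\sigma_K(\omega)-\operatorname{sgn}n+\frac{2r(p-r)}{p^2}\,n.\tag{1}$$
See [CG, Lemma 3.1] and [Gi, Theorem 3.6].

## 3. Hiding a trace

The following construction is a version of the cork modifications of Akbulut–Matveyev [AM2] and Akbulut–Yasui [AY]. We perform it for both orientations at once.

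Let $x\cup y$ be the link defining the Akbulut cork. Its components are unknots with linking number $\pm1$. Let $M^+$ be the manifold obtained by dotting $x$ and giving $y$ framing $0$. Let $M^-$ be obtained by exchanging these roles. Both are contractible, and they have the same boundary. The manifold $M^+$ has a Legendrian diagram in Gompf's standard form with $tb(y)=1$ [AM1].

Fix $p\ge1$. Let $\mu$ be a small meridian of $x$. Let $m$ be the closure of the positive braid $\sigma_1\cdots\sigma_{p-1}$ in a $0$-framed neighborhood of $\mu$. Then $m$ is an unknot, and it bounds a disk disjoint from $y$.

The *move of type $\pm$* on a framed curve in a Kirby diagram has three steps:

- add a split copy of $x\cup y\cup m$;
- take the connected sum of the curve with $m$, keeping its framing coefficient;
- decorate $x\cup y$ as in $M^\pm$.

The *mirror move* uses the mirror image of $x\cup y\cup m$.

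Let $V=X_n(J)$. For $\alpha,\beta\in\{+,-,0\}$, let $V_{\alpha\beta}$ be the result of applying to $J$ the move of type $\alpha$ and the mirror move of type $\beta$. Type $0$ means that the move is omitted. Thus
$$V_{00}=V,\qquad \overline{V_{\alpha\beta}}=(\overline V)_{\beta\alpha}.$$
Each $V_{\alpha\beta}$ is a contractible manifold with one 2-handle $h$ attached. It is therefore simply connected with $H_2=\mathbb Z$.

**Lemma 3.1.**

- (a) *$V_{+0}$ and $V_{-0}$ are homeomorphic rel boundary. So are $V_{++}$ and $V_{--}$.*
- (b) *$V_{\alpha\beta}$ embeds in $V_{0\beta}$ and in $V_{\alpha0}$, and hence in $V$.*
- (c) *$V$ embeds in $V_{--}$.*
- (d) *Given $r$, for all large $p$ the manifold $V_{+0}$ has a Stein structure with $|c_1(e)|\ge r$, where $e$ generates $H_2$.*
- (e) *If $V$ is the $(+1)$-trace of the unknot, then $V_{-0}\cong R\#\mathbb{CP}^2$. Here $R$ is contractible, and both $R$ and $\overline R$ embed in $B^4$.*

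*Proof.* (a) By Freedman [F], the identity $\partial M^+\to\partial M^-$ extends to a homeomorphism. Extend it by the identity over $h$.

(b) By symmetry it suffices to undo the first move. Attach a $0$-framed 2-handle along a further meridian $\mu'$ of $x$. Sliding a strand over $\mu'$ changes a crossing between that strand and $x$. After $p$ such slides, the diagram is the split union of the diagram of $V_{0\beta}$ and $x\cup y\cup\mu'$. The framing of $h$ is unchanged.

If $\alpha=+$, then $\mu'$ cancels the dotted circle $x$, leaving the $0$-framed unknot $y$.

If $\alpha=-$, sliding $x$ over $\mu'$ changes self-crossings of $x$. Since $x$ is homotopic to the core of the solid torus $S^3\setminus y$, we can turn it into a meridian of the dotted circle $y$. This pair cancels, leaving the $0$-framed unknot $\mu'$.

In either case, attaching a 3-handle now gives $V_{0\beta}$.

(c) In $\partial M^-$, the $0$-framed neighborhood of $\mu$ is isotopic to the belt region of the 2-handle $x$, with its product framing. That handle is a 4-ball, and $m$ is an unknot in its boundary. So $m$ bounds a disk in $M^-$ that induces the framing $0$.

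Hence $m\#\overline m$ bounds such a disk $\Delta$ in $M^-\natural\overline{M^-}$. The handle $h$ is attached along $\partial\Delta$ with $J$ tied in locally. The union of $h$ and a tubular neighborhood of $\Delta$ is $X_n(J)$.

(d) Draw $m$ above the front of $y$, as a positive braid running through the 1-handle. This front has no cusps, so $tb(m)=p-1$. Its connected sum with a fixed Legendrian representative of $J$ has $tb=p+tb(J)$. For large $p$, stabilize it $\ell=p+tb(J)-n-1$ times. Both 2-handles now have framing $tb-1$, so $V_{+0}$ is Stein [Go].

The generator $e$ runs once over $h$. By Gompf's formula, $c_1(e)$ is the rotation number of the attaching curve of $h$ plus a fixed multiple of $\operatorname{rot}(y)$. Taking all stabilizations positive, or all negative, gives two values that differ by $2\ell$. One of them has absolute value at least $\ell$.

(e) Here $h$ is attached along the $(+1)$-framed unknot $m$, which is split from the dotted circle $y$. Blow it down. The result $R$ has one 1-handle and one 2-handle, which runs algebraically once over the 1-handle. So $R$ is contractible and its double is $S^4$ [Ma]. $\square$

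## 4. Closing up

We use Davis's reflection trick [Da]. It was first applied to exotic 4-manifolds by Davis, Hayden, Huang, Ruberman and Sunukjian [DHHRS]. We allow different chambers to be filled differently.

Let $Y$ be a closed connected 3-manifold with a flag triangulation, and let $\mathcal V$ be its vertex set. We can make $\mathcal V$ as large as we like by barycentric subdivision. Put $\Lambda=(\mathbb Z/2)^{\mathcal V}$. Call $a\in\Lambda$ even or odd according to its coordinate sum.

**Lemma 4.1.** *For each $a\in\Lambda$, let $W_a$ be a compact simply connected 4-manifold with boundary $Y$. There is a closed 4-manifold $X$ with the following properties.*

1. *$X$ is the union of the* chambers *$W_a$ ($a$ even) and $\overline{W_a}$ ($a$ odd), glued along their boundaries by a rule that depends only on the triangulation.*
2. *Every knot trace embedded in $X$ embeds in a finite boundary sum of copies of the chambers.*
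3. *If every $W_a$ is contractible, then $X$ is aspherical.*

By (1), replacing a chamber by one homeomorphic to it rel boundary preserves the homeomorphism type of $X$.

*Proof.* We may work in the PL category, because a PL 4-manifold has a smoothing that is unique up to diffeomorphism.

Let $G$ be the right-angled Coxeter group generated by $\mathcal V$, in which adjacent vertices commute. Its abelianization is $\Lambda$; write $[g]$ for the image of $g$. Let $D_v\subset Y$ be the 3-cell dual to $v$. Set
$$\mathcal U=\Big(\coprod_{g\in G}\{g\}\times W_{[g]}\Big)\Big/\big((g,z)\sim(gv,z)\text{ for }z\in D_v\big).$$
Near the chamber boundaries this is Davis's construction, which involves only a collar of $Y$. So $\mathcal U$ is a PL manifold, and it is oriented by reversing the odd chambers. The commutator subgroup $[G,G]$ acts freely, properly and cocompactly, preserving orientation. Let $X$ be the quotient. This gives (1).

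Order $G$ by non-decreasing word length $|\cdot|$. The chamber of $g\neq1$ meets the union of the earlier chambers in the union of the cells $D_v$ with $|gv|<|g|$. These vertices span a simplex, and the union of their dual cells is a 3-ball ([Da, Remark 10.6]; see also [DHHRS, Lemmas 3.1 and 3.2]).

Hence $\mathcal U$ is an increasing union of finite boundary sums of chambers, and every compact subset lies in the interior of one of them. A trace in $X$ is simply connected, so it lifts to $\mathcal U$. This proves (2). If all chambers are contractible, then so is $\mathcal U$, which proves (3). $\square$

## 5. Proof of Theorem B

Apply Lemma 3.1 to the $(+1)$-trace $V$ of the unknot, with $r=2g(K)$. Put $S=V_{+0}$. Then:

- $S$ is Stein, with $|c_1(e)|\ge2g(K)$;
- $S$ embeds in $V\subset\mathbb{CP}^2$, so $e^2\geq0$;
- $S$ is homeomorphic rel boundary to $R\#\mathbb{CP}^2$.

Apply Lemma 4.1 to $Y=\partial R$, with at least $k$ even chambers. Taking every $W_a=R$ gives an aspherical manifold $Z$. Replace $k$ even chambers by $S$, and call the result $X'$. It is homeomorphic to $X=Z\#k\mathbb{CP}^2$.

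Any crossing change can be realized by a full twist of prescribed sign on two strands. So $K$ is slice in $\#^k\mathbb{CP}^2$, and hence in $X$.

Suppose that $K$ is slice in $X'$. By Lemma 4.1(2), some $X_n(\overline K)$ embeds in a boundary sum of copies of $S$, $R$ and $\overline R$. The last two embed in $B^4$, so $X_n(\overline K)$ embeds in $\natural^mS$ for some $m\ge1$. By Lemma 2.1, its generator maps to zero. Since $\natural^mS$ embeds in $\#^m\mathbb{CP}^2$, the knot $K$ is H-slice there. This contradicts the hypothesis.

Now let $C$ be the Conway knot, which has unknotting number one. Piccirillo [P] found a knot $C'$ with $X_0(C')\cong X_0(C)$ and $s(C')=2$. If both $C$ and $\overline C$ were H-slice in connected sums of copies of $\mathbb{CP}^2$, the trace embedding lemma would give the same for $C'$ and $\overline{C'}$. A knot that is H-slice in $\#^m\mathbb{CP}^2$ has $s\ge0$ [MMSW], whereas $s(\overline{C'})=-2$. So $C$ or $\overline C$ satisfies the hypothesis. $\square$

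## 6. Proof of Theorem A

Assume that $K$ is nontrivial and does not detect exotica. Then neither does $\overline K$. Applying Theorem B to both knots proves (1).

For (2), put $A=X_0(\overline K)$. Let $\mathcal A$ be the class of finite boundary sums of copies of $A$ and $\overline A$.

**Step 1: $A$ embeds in a member of $\mathcal A$, inducing zero on $H_2$.**

Apply Lemma 3.1 to $A$ and to $\overline A$, with $r=2g(K)$ and the same large $p$. This gives Stein domains
$$S_1=A_{+0}\subset A,\qquad S_2=(\overline A)_{+0}\subset\overline A.$$
Their intersection forms vanish. Moreover, $A_{++}$ embeds in $S_1$, and $\overline{A_{++}}$ embeds in $S_2$.

In Lemma 4.1, take every $W_a=A_{--}$ to obtain $X$, and every $W_a=A_{++}$ to obtain $X'$. These manifolds are homeomorphic. By Lemma 3.1(c), $K$ is slice in $X$. Our assumption then implies that $K$ is slice in $X'$.

Hence some $X_n(\overline K)$ embeds in a boundary sum of copies of $S_1$ and $S_2$. By Lemma 2.1 its generator maps to zero, and in particular $n=0$. Compose with the embeddings $S_1\subset A$ and $S_2\subset\overline A$.

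**Step 2: iteration.**

Reversing orientation gives the same conclusion for $\overline A$. Taking boundary sums gives it for every member of $\mathcal A$. So there is a chain
$$A=A_0\subset A_1\subset A_2\subset\cdots,\qquad A_i\in\mathcal A,$$
in which each term lies in the interior of the next and each inclusion is zero on $H_2$.

Fix $n$. Let $N$ be any closed simply connected 4-manifold containing $A_{n+1}$. Put $E_i=N\setminus\operatorname{int}A_i$, which is connected. Duality gives exact sequences, natural in $i$:
$$0=H^1(A_i)\to H_2(E_i)\to H_2(N)\to H^2(A_i)\to H_1(E_i)\to0.$$
The map $H_2(N)\to H^2(A_i)=\operatorname{Hom}(H_2(A_i),\mathbb Z)$ is the intersection pairing. It vanishes for $i\le n$. For these $i$ we obtain
$$H_2(E_i)\cong H_2(N),\qquad H_1(E_i)\cong H^2(A_i).$$

For $i<n$, the map $H_1(E_{i+1})\to H_1(E_i)$ is dual to $H_2(A_i)\to H_2(A_{i+1})$, so it is zero. Thus $\pi_1(E_{i+1})$ maps into the commutator subgroup of $\pi_1(E_i)$. By induction, $\pi_1(E_n)$ maps into the $n$-th derived subgroup $\pi_1(E_0)^{(n)}$.

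Represent any basis of $H_2(N)$ by connected embedded surfaces in $E_n$. By tubing within $E_n$, cancel all pairs of intersection points of opposite sign between any two of them. We have proved:

> $(*)$ Every basis of $H_2(N)\cong H_2(E_0)$ is represented by embedded surfaces in $E_0$ whose geometric intersections realize their algebraic intersection numbers, and whose fundamental groups map into $\pi_1(E_0)^{(n)}$.

Here $E_0$ is the exterior of a null-homologous slice disk for $K$ in $N$. Its boundary is $S^3_0(K)$, and $H_1(E_0)\cong\mathbb Z$ is generated by the meridian.

**Step 3: choosing $N$.**

By part (1), every member of $\mathcal A$ embeds in some $\#^m\mathbb{CP}^2$. For this $N$ and its standard basis, the surfaces in $(*)$ are disjoint. This is the definition of $K$ being $n$-positive [CHH]. Taking $N=\#^m\overline{\mathbb{CP}}^2$ shows in the same way that $K$ is $n$-negative. So $K$ is $n$-bipolar.

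Finally, let $N$ be the double of $A_{n+1}$, which is a connected sum of copies of $S^2\times S^2$. Then $E_0$ is spin. For a hyperbolic basis, $(*)$ provides an $(n)$-Lagrangian with $(n)$-duals. So $E_0$ is an $(n)$-solution for $K$ in the sense of [COT]. $\square$

## 7. Proof of Theorem C

**Lemma 7.1.** *Suppose that $X_0(J)$ embeds in the interior of $B=\natural_{j=1}^mX_0(J_j)$, with generator $\sum d_je_j$. Then*
$$\sigma_J(\omega)=\sum_j\sigma_{J_j}(\omega^{d_j})$$
*for every root of unity $\omega$ of sufficiently large prime order.*

*Proof.* Remove $\operatorname{int}X_0(J)$ from $B$, and attach $m-1$ three-handles along the connected sum spheres of $\partial B$. The result $E$ is a cobordism from $S^3_0(J)$ to $\coprod S^3_0(J_j)$. It has Euler characteristic $0$ and zero intersection form.

Since $B$ is simply connected with zero intersection form, $H_1(E)=\mathbb Z$, generated by the meridian of $J$. The meridian of $J_j$ bounds a cocore disk in $B$, so it represents $\pm d_j$.

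Use twisted coefficients in $\mathbb Q(t)$. Since $H_1(E;\mathbb Z)=\mathbb Z$, the Alexander module of $E$ is torsion. So the twisted groups $H_0(E)$ and $H_1(E)$ vanish. Let $z$ be the number of indices with $d_j=0$. The coefficients are trivial on the corresponding $z$ boundary components, and the other components are acyclic. Hence $H_0(\partial E)$ and $H_2(\partial E)$ both have rank $z$.

The group $H_3(E)$ is dual to $H_1(E,\partial E)\cong H_0(\partial E)$, so it has rank $z$. By the Euler characteristic, $H_2(E)$ also has rank $z$. The map $H_2(\partial E)\to H_2(E)$ is injective, because $H_3(E,\partial E)\cong H^1(E)=0$. It is therefore onto, and the twisted intersection form vanishes.

The same holds after setting $t=\omega$, for all but finitely many $\omega\in S^1$. Now apply (1) with $n=0$. $\square$

For $q\in\Pi$, put $V^q=X_0(T_{2,q})$. This manifold is Stein, since $T_{2,q}$ has a Legendrian representative with $tb=q-2\ge1$. Apply Lemma 3.1 to all the $V^q$ and $\overline{V^q}$, with $r=\max\Pi$ and a common large $p$. Set
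$$W_I=\Big(\mathop{\natural}_{q\in I}V^q_{--}\Big)\ \natural\ \Big(\mathop{\natural}_{q\in\Pi\setminus I}V^q_{++}\Big).$$
These manifolds are all homeomorphic rel boundary. Construct $X_I$ by Lemma 4.1, using $W_I$ for one even chamber and $W_\emptyset$ for all the others. The $X_I$ are pairwise homeomorphic. If $q\in I$, then $X_I$ contains $V^q$, so $\overline{T_{2,q}}$ is slice in $X_I$.

Let $q\in\Pi\setminus I$, and let $J$ be $T_{2,q}$ or its mirror. Suppose that some $X_n(J)$ embeds in $X_I$. By Lemmas 4.1(2) and 3.1(b), it embeds in a boundary sum of Stein domains of two kinds:

- copies of $V^{q'}$, with $q'\in I$;
- copies of $V^{q'}_{+0}$ and $(\overline{V^{q'}})_{+0}$, with $q'\in\Pi$.

All their intersection forms vanish, so $n=0$. Since $2g(J)=q-1<r$, Lemma 2.1 shows that the generator has coefficient zero on every summand of the second kind. Embed those summands in $V^{q'}$ or $\overline{V^{q'}}$, and apply Lemma 7.1. On a dense subset of the circle we obtain
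$$\sigma_J(\omega)=\sum_j\sigma_{T_{2,q_j}}(\omega^{d_j}),\qquad q_j\in I.$$

The left side jumps at $e^{\pi i/q}$. The function $\sigma_{T_{2,q_j}}$ is locally constant away from the primitive $2q_j$-th roots of unity, and no power of $e^{\pi i/q}$ is such a root. So the right side is constant near $e^{\pi i/q}$. This is a contradiction. $\square$

## 8. Proof of Theorem D

We use the following result of Stipsicz and Szabó [SS, Theorem 1.3 and §4].

> There are closed 4-manifolds $X'$ homeomorphic to $Z_1\#\overline{\mathbb{CP}}^2$ whose universal cover $\widetilde X$ is homeomorphic to $\mathbb{CP}^2\#3\overline{\mathbb{CP}}^2$. The manifold $\widetilde X$ has Seiberg–Witten basic classes, and no two of them differ by a class of square $-4$.

The last property is the criterion by which they prove irreducibility. Fix such an $X'$.

**Lemma 8.1.** *For every $N\ge1$ there is a knot $K_N$ such that:*

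1. *$K_N$ is slice in $\overline{\mathbb{CP}}^2$;*
2. *$K_N$ is H-slice in $\#^N\mathbb{CP}^2$;*
3. *$|\sigma_{K_N}(\omega)|=2N$ whenever $\operatorname{Re}\omega\le-\frac12$.*

*Proof.* Let $L=Q\cup c$ be the plat closure of the 4-braid $\sigma_2^2\sigma_1^2\sigma_2^{-4}$, where $Q$ contains the first two strands. This is the two-bridge link with fraction
$$2+\cfrac{1}{-2+\cfrac1{-4}}=\frac{14}{9},$$
known as the Mazur link. Both components are unknotted. The two $\sigma_1$ crossings are self-crossings of $Q$, and changing one of them gives the Hopf link. Replace $L$ by its mirror if necessary, so that this crossing is positive.

Regard $Q$ as a winding number one pattern in the solid torus complementary to $c$. Let $P$ be obtained from $Q$ by a full twist of the solid torus, of sign $\varepsilon$. Define
$$K_0=U,\qquad K_N=P(K_{N-1}),$$
where $U$ is the unknot.

(1) The twist changes the framing of a winding number one curve by $\varepsilon$. By induction, it therefore carries the iterated pattern $Q^N$ to $P^N$. Since $Q^N(U)=U$, the knot $K_N$ is obtained from an unknot by a single full twist of sign $\varepsilon$. For one choice of $\varepsilon$, such knots are slice in $\overline{\mathbb{CP}}^2$. Fix that choice.

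(2) Changing one positive crossing turns $P$ into the core of the solid torus, and so turns $K_N$ into $K_{N-1}$. Thus $K_N$ is unknotted by changing $N$ positive crossings. This makes it H-slice in $\#^N\mathbb{CP}^2$, just as the right-handed trefoil is H-slice in $\mathbb{CP}^2$.

(3) The standard two-bridge presentation of the link group is $\langle a,b\mid aw=wa\rangle$, where
$$w=ba^{-1}b^{-1}ab^{-1}a^{-1}ba^{-1}b^{-1}ab^{-1}a^{-1}b.$$
The exponents are $(-1)^{\lfloor 9i/14\rfloor}$ for $1\le i\le 13$. Abelianizing the Fox derivative $\partial w/\partial b$ gives
$$\Delta_L(u,v)\doteq u+u^{-1}+v+v^{-1}-uv-u^{-1}v^{-1}-1.$$
Twisting does not change the link exterior. The Torres formula, applied to the twisted link, gives $\Delta_{K_1}(t)\doteq\Delta_L(t,t^{\pm1})$. So the normalized Alexander polynomial of $K_1$ is
$$2t-3+2t^{-1}\qquad\text{or}\qquad -t^2+2t-1+2t^{-1}-t^{-2}.$$

At a point $\omega\in S^1$ with real part $\gamma\le-\frac12$, these equal $4\gamma-3$ and $1+4\gamma-4\gamma^2$. Both are negative, so $\sigma_{K_1}(\omega)\equiv2\pmod 4$. One crossing change unknots $K_1$, so $|\sigma_{K_1}(\omega)|=2$. The satellite formula [Li] for winding number one gives $\sigma_{K_N}=N\sigma_{K_1}$. $\square$

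Put $K=K_{21}$. It is slice in $Z_1\#\overline{\mathbb{CP}}^2$ by Lemma 8.1(1). Suppose that it is slice in $X'$, by a disk of class $\xi$. Modulo torsion, $\xi$ is $d\ge0$ times a generator of $H_2(X')$. Hence $X_{-d^2}(\overline K)$ embeds in $X'$.

**Case 1: $d\ne1$.** We use signatures, in the spirit of Gilmer [Gi] and Yasuhara [Y].

Let $E$ be the complement of the interior of the trace, so that $\partial E=S^3_{d^2}(K)$. In the exact sequence
$$H_2(X')\to H_2(X',E)=\mathbb Z\to H_1(E),$$
the first map is intersection with $\xi$, and its image is $d\mathbb Z$. So the meridian has order $d$ in $H_1(E)$, or infinite order if $d=0$.

Choose a prime $p\mid d$, taking $p=2$ if $d=0$, and write $d=pj$. Put $r=\lfloor p/2\rfloor$ and $\omega=e^{2\pi ir/p}$. Then $\operatorname{Re}\omega\le-\frac12$. The group of roots of unity of $p$-power order is divisible. So there is a character $\chi$ of $H_1(E)$, of $p$-power order, that sends the meridian to $\omega$.

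The $\chi$-twisted cellular chain complex is defined over $\mathbb Z[\zeta]$, where $\zeta$ is a root of unity of $p$-power order. Modulo $1-\zeta$, it becomes the ordinary chain complex over $\mathbb F_p$. Ranks of matrices can only drop under this reduction, so
$$\dim H_2(E;\mathbb C_\chi)\le\dim H_2(E;\mathbb F_p).$$
Over any field, $H_2(E)$ injects into $H_2(X')$, because $H_3(X',E)=0$. Also $\dim H_2(X';\mathbb F_p)\le3$ and $b_2(X')=1$. Therefore $|\operatorname{sign}_\chi E|\le3$ and $|\operatorname{sign}E|\le1$.

Formula (1) and Lemma 8.1(3) now give
$$\big|\,42-2r(p-r)j^2\,\big|\le5.$$
For $p=2,3,5,7$, the term $2r(p-r)j^2$ equals $2j^2$, $4j^2$, $12j^2$, $24j^2$ respectively. For $p\ge11$ it is at least $60$. It never lies in the interval $[37,47]$, so this case is impossible.

**Case 2: $d=1$.** As in [LP], we lift the trace to the double cover. Then $K$ is slice in $\widetilde X$, by a disk of class $\eta$ with $\eta^2=-1$.

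By Lemma 8.1(2), $\overline K$ is H-slice in $\#^{21}\overline{\mathbb{CP}}^2$. The two disks glue to an embedded sphere of class $\eta$ in
$$\widehat X=\widetilde X\,\#\,21\overline{\mathbb{CP}}^2.$$
So $\widehat X\cong M\#\overline{\mathbb{CP}}^2$ for some $M$, with exceptional class $\eta$. Let $\epsilon$ be the sum of the 21 original exceptional classes. We identify homology and cohomology by Poincaré duality.

These manifolds have $b^+=1$, so each has two chamber invariants $SW^\pm$. Both satisfy the blow-up formula [FS]: adding an odd multiple of the new exceptional class preserves the invariant, provided the resulting formal dimension is non-negative.

On $\widetilde X$, a class of non-negative formal dimension has square at least $6$. Its invariant in the sense of [SS], the small-perturbation invariant, is $SW^+$ or $SW^-$ according to which component of the positive cone contains it.

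Write a basic class of $\widetilde X$ as $\kappa+a\eta$, with $\kappa\cdot\eta=0$ and $a$ odd. For every odd $b$ with $|b|\le|a|$, the class $\kappa+b\eta$ has non-negative formal dimension and lies in the same component of the positive cone. The blow-up formula gives
$$SW^\pm_{\widetilde X}(\kappa+b\eta)=SW^\pm_{\widehat X}(\kappa+b\eta+\epsilon)=SW^\pm_M(\kappa+\epsilon),$$
which does not depend on $b$. So $\kappa+\eta$ and $\kappa-\eta$ are both basic classes of $\widetilde X$. Their difference has square $-4$, a contradiction.

Hence $K_{21}$ is not slice in $X'$. $\square$
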